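\documentclass[12pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{{\bf q.e.d.}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Fp}{{\mathbb F}_p}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\fY}{{\mathfrak Y}}
\newcommand{\fc}{{\mathfrak c}}
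\newcommand{\m}{{\mathfrak m}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\wt}{\widetilde}

\newcommand{\maintheorem}{Let $k$ be a perfect field of characteristic $p>0$, and let $d\ge3$. Then there exists a $d$-dimensional complete normal local domain of mixed characteristic, with residue field $k$, that is regular outside the closed point and has no maximal Cohen-Macaulay module.}
\newcommand{\everyring}{Let $D$ be a complete Noetherian local domain whose residue field has positive characteristic. Then $D$ has a module-finite extension domain without maximal Cohen-Macaulay modules if and only if $\dim D\ge3$.}
\newcommand{\arithmetic}{For every prime $p$ and every $d\ge3$, there exists a $d$-dimensional normal local domain $A$ of mixed characteristic, essentially of finite type over $\Z$, with residue field $\Fp$ and regular punctured spectrum, such that neither $A$ nor its completion has a maximal Cohen-Macaulay module.}

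\begin{document}
\title{Isolated singularities of mixed characteristic without maximal Cohen-Macaulay modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Hochster's small Cohen-Macaulay conjecture is false in mixed characteristic in dimension three, the least possible dimension. For every prime $p$ and every $d\ge3$, we construct a $d$-dimensional complete normal isolated singularity of mixed characteristic $(0,p)$ that has no finitely generated maximal Cohen-Macaulay module. There are examples essentially of finite type over $\Z$ as well. For these rings the Cohen-Macaulay cone in the Grothendieck group modulo numerical equivalence is zero.

As an application, every complete local domain of dimension at least three and of positive residue characteristic has a finite extension domain without such modules.
\end{abstract}

\section{Introduction}

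For a Noetherian local domain $A$, Kurano~\cite{K2} introduced the Grothendieck group modulo numerical equivalence $\overline{G_0(A)}$. He proved that it is a lattice of finite rank if, for instance, $A$ is essentially of finite type over a field or over $\Z$. Two objects in $\overline{G_0(A)}_\R$ govern questions of positivity. One is the fundamental class $\overline{\mu_A}$, which computes Dutta multiplicities. The other is the cone $C_{CM}(A)$ spanned by the maximal Cohen-Macaulay modules~\cite{CK}. In this paper, a maximal Cohen-Macaulay module is always non-zero and finitely generated.

The first question about this cone is whether it can be zero. Hochster's small Cohen-Macaulay conjecture~\cite{Ho} predicts that every complete local domain has a maximal Cohen-Macaulay module. It is equivalent to the assertion that $\overline{\mu_A}\in C_{CM}(A)$ for all complete local domains $A$ (Theorem~1.3 in \cite{K1}; see also \cite{KO}). Much of its interest came from mixed characteristic, where it implies the positivity of Serre's intersection multiplicities (see Section~1 of \cite{BHM}).

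The conjecture holds in dimension at most two, by normalization. In characteristic $p$ it holds for graded rings over a perfect field that are Cohen-Macaulay outside the vertex (Hartshorne, Peskine--Szpiro and Hochster; see \cite{BHM}), and for F-pure rings of dimension three (Schoutens~\cite{Sch}). Bhatt~\cite{Bh} showed that the variant for algebras fails in characteristic $p$.

The conjecture was recently disproved in equal characteristic zero. Anghel~\cite{An1} treated the graded version, and Chen~\cite{Ch} and OpenAI~\cite{O} gave complete local counterexamples of dimension three. We refer to \cite{An2} for a survey and for the role of Bogomolov's inequality. Anghel and Chindea~\cite{AC} obtained examples of mixed characteristic, which do not even have lim Cohen-Macaulay sequences. Their examples have dimension at least four and a singular locus of positive dimension.

These results leave open the case of dimension three in mixed characteristic, and the case of isolated singularities in mixed characteristic. For a normal ring of either kind, all localizations of residue characteristic zero are Cohen-Macaulay, so no obstruction is inherited from characteristic zero by localization. Our main result settles both cases.

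\medskip\noindent
{\bf Theorem~\ref{main}} {\it\maintheorem}
\medskip

The obstruction is not an asymptotic one: our rings do have lim Cohen-Macaulay sequences (Proposition~\ref{lim}). In Section~\ref{app} we also show that the failure occurs over every ring of dimension at least three and positive residue characteristic, and that it occurs on arithmetic schemes.

\medskip\noindent
{\bf Theorem~\ref{every}} {\it\everyring}

\medskip\noindent
{\bf Theorem~\ref{arith}} {\it\arithmetic}
\medskip

For the ring $A$ of Theorem~\ref{arith}, the finiteness theorem of \cite{K2} applies, and $C_{CM}(A)=0$. Thus $\overline{\mu_A}$ is not even in the closure of $C_{CM}(A)$.

We build the rings first in characteristic $p$ (Theorem~\ref{charp}), and then change the characteristic. In Section~\ref{frames} we study singularities on whose punctured spectrum the Frobenius map is a torsor under a unipotent group scheme. For them, Frobenius pull-back preserves maximal Cohen-Macaulay modules. We deduce that there is no such module of rank $r$ if the action is trivial to a high order, depending on $r$, in terms of some system of parameters. Section~\ref{cusp} constructs singularities of this kind from additive automorphisms of affine space. Section~\ref{tower} constructs a tower of Artin-Schreier coverings. A maximal Cohen-Macaulay module at the bottom yields one of the same rank at every stage. Along the tower the parameters acquire arbitrarily small order, while the order to which the action is trivial stays bounded below. This excludes every rank. In Section~\ref{proof} we pass to mixed characteristic without changing the dimension, by a congruence that controls modules of all ranks at once.

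Several ingredients are adapted from earlier work. The gluing in Section~\ref{cusp} imitates Mumford's construction~\cite{Mu} and Tsuchihashi's cusps~\cite{Ts}. The torus is replaced by a power of the additive group with a ring of endomorphisms, as in Anderson's $t$-modules~\cite{And}; compare the compactification of H\'enon maps in \cite{HPV}. Lemma~\ref{uniform} uses a test element argument in the manner of Hochster and Huneke~\cite{HH}. The change of characteristic is a form of the principle of close local fields of Krasner and Deligne~\cite{De}, combined with a lifting of modules as in Maranda~\cite{Ma} and Elkik~\cite{El}.

\section{Cohen-Macaulay bundles and frames}\label{frames}

We fix a prime $p$, a perfect field $k$ of characteristic $p$ and an integer $d\ge3$. The letter $Q$ always stands for a power of $p$. By an {\em isolated singularity} we mean a $d$-dimensional complete normal local domain with regular punctured spectrum. We freely use two theorems of Kunz~\cite{Ku1,Ku2}: a Noetherian ring of characteristic $p$ is regular if and only if its Frobenius map $F$ is flat, and it is excellent if $F$ is finite.

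In this section $(R,\m)$ is an isolated singularity with coefficient field $k$, and $U=\Spec R\setminus\{\m\}$.

\begin{Definition}
A vector bundle $\cV$ on $U$ is {\em unipotent} if it has a finite filtration whose quotients are isomorphic to $\cO_U$. A vector bundle $\cN$ on $U$ is {\em Cohen-Macaulay} if $H^i(U,\cN)=0$ for $0<i<d-1$.
\end{Definition}

The module $N=H^0(U,\cN)$ is finitely generated and reflexive, and $H^i(U,\cN)=H^{i+1}_\m(N)$ for $i>0$. Since $U$ is regular, maximal Cohen-Macaulay modules correspond in this way to non-zero Cohen-Macaulay bundles of the same rank.

\begin{Lemma}\label{unip}
Let $\cN$ be a Cohen-Macaulay bundle on $U$.
\begin{itemize}
\item[(1)] If $\cV$ is unipotent, then $\cN\otimes\cV$ is Cohen-Macaulay.
\item[(2)] The functor $H^0(U,\cN\otimes-)$ takes a short exact sequence of unipotent bundles to a short exact sequence, which splits over $k[[t_1,\dots,t_d]]$ for every system of parameters $t_1,\dots,t_d$.
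\item[(3)] If $\pi:U'\to U$ is a torsor under a finite $p$-group, then $\pi^*\cN$ is Cohen-Macaulay on each connected component of $U'$.
\end{itemize}
\end{Lemma}

\begin{proof}
The long exact cohomology sequence gives (1). Since $d\ge3$, a Cohen-Macaulay bundle has no $H^1$, and its module of sections is free over $k[[t_1,\dots,t_d]]$. This gives (2). The regular representation of a $p$-group over $\Fp$ has a filtration with trivial quotients. Hence $\pi_*\cO_{U'}$ is unipotent, and (3) follows from (1) by the projection formula.
\end{proof}

\begin{Definition}\label{frame}
Let $e\ge1$ and $q=p^e$. A {\em frame of level $e$} on $R$ is a family of $\cO_U^q$-linear maps $D_\alpha:\cO_U\to\cO_U$, for $\alpha\in\{0,\dots,q-1\}^d$, with $D_0={\rm id}$ and the following properties:
\begin{itemize}
\item[(a)] $D_\alpha(ab)=\sum_{\beta\le\alpha}D_\beta(a)D_{\alpha-\beta}(b)$;
\item[(b)] $D_\alpha D_\beta=\binom{\alpha+\beta}{\alpha}D_{\alpha+\beta}$, the right side being $0$ if $\alpha+\beta$ is out of range;
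\item[(c)] the map $a\otimes b\mapsto a\sum_\alpha D_\alpha(b)h^\alpha$ is an isomorphism
\[
\cO_U\otimes_{\cO_U^q}\cO_U\longrightarrow\cO_U[h_1,\dots,h_d]/(h_1^q,\dots,h_d^q).
\]
\end{itemize}
We set $\omega=(q-1,\dots,q-1)$.
\end{Definition}

We also regard the $D_\alpha$ as $\cO_U$-linear endomorphisms of $F^e_*\cO_U$.

\begin{Lemma}\label{filtration}
Suppose that $R$ has a frame of level $e$. Then the image of $D_\omega$ is the subsheaf $\cO_U$ of $F^e_*\cO_U$, and the bundles $F^e_*\cO_U$, $F^e_*\cO_U/\cO_U$ and $\ker D_\omega$ are unipotent.
\end{Lemma}

\begin{proof}
List the indices as $0=\alpha_0,\alpha_1,\dots,\omega$, with $|\alpha_j|$ non-decreasing. Put $\cF_j=\bigcap_{i>j}\ker D_{\alpha_i}$. It is enough to show that $\cF_0=\cO_U^q$, and that $D_{\alpha_j}$ maps $\cF_j$ onto $\cF_0$ with kernel $\cF_{j-1}$. This can be checked after the faithfully flat base change $\cO_U^q\to\cO_U$. By (b), the isomorphism (c) turns $1\otimes D_\alpha$ into the operator $h^\beta\mapsto\binom\beta\alpha h^{\beta-\alpha}$. Then $\cF_j$ becomes the span of $h^{\alpha_0},\dots,h^{\alpha_j}$, and the assertion is clear.
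\end{proof}

For a system of parameters $\underline t=t_1,\dots,t_d$ of $R$, put
\[
S=k[[t_1,\dots,t_d]],\qquad V=S[t_2/t_1,\dots,t_d/t_1]_{(t_1)} .
\]
Thus $V$ is the ring of the order valuation of $S$. Let $B(\underline t)$ be the integral closure of $V$ in $\Frac R$. It is a semi-local principal ideal domain, finite over $V$. For an $R$-module $N$ we write $N_V=N\otimes_SV$.

The exponent in the next proposition depends neither on $R$ nor on $\underline t$.

\begin{Proposition}\label{lattice}
Suppose that $R$ has a frame. Then every maximal Cohen-Macaulay module $N$ satisfies $t_1^d\,B(\underline t)\,N_V\subset N_V$ inside $N\otimes_R\Frac R$.
\end{Proposition}

\begin{proof}
Put $t=t_1$ and $B=B(\underline t)$, and let $e$ be the level of the frame. Take $Q=p^{ej}$ so large that $t^QB\subset R_V$. Let $\cN$ be the bundle of $N$, put $N'=H^0(U,(F^{ej})^*\cN)$, and let $\Phi:N\to N'$ be the natural map. It satisfies $\Phi(ax)=a^Q\Phi(x)$.

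We have $F^e_*(F^e)^*\cN=\cN\otimes F^e_*\cO_U$. By Lemmas~\ref{unip} and \ref{filtration}, the bundle $(F^e)^*\cN$ is Cohen-Macaulay, and $N\to H^0(U,\cN\otimes F^e_*\cO_U)$ splits over $S$. Repeating this $j$ times, we obtain an additive map $\psi:N'\to N$ with $\psi\Phi={\rm id}$ and $\psi(a^Qx')=a\psi(x')$ for $a\in S$. Both maps extend to the localizations at $S\setminus\{0\}$.

The ring $V$ is spanned over $V^Q$ by the monomials $t^{a_1}\prod_{i\ge2}(t_i/t)^{a_i}$ with $0\le a_i<Q$. Hence $t^{(d-1)Q}V\subset V^QS$, and therefore $t^{d-1}\psi(N'_V)\subset N_V$. For $b\in B$ and $x\in N_V$, the element $\Phi(tbx)=t^Qb^Q\Phi(x)$ lies in $N'_V$. Thus $t^dbx=t^{d-1}\psi\Phi(tbx)\in N_V$.
\end{proof}

\begin{Theorem}\label{criterion}
For each $r\ge1$ there is an integer $M=M(p,d,r)$ with the following property. Suppose that $R$ has a frame of level $r$ and a system of parameters $\underline f$ such that
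\[
D_\alpha\bigl(B(\underline f)\bigr)\subset f_1^M B(\underline f)\qquad\mbox{for all $\alpha\ne0$}.
\]
Then $R$ has no maximal Cohen-Macaulay module of rank $r$.
\end{Theorem}

\begin{proof}
Let $X_1,\dots,X_r$ be commuting $r\times r$ matrices over a commutative $\Fp$-algebra with $X_i^p=0$. Over a field their product is zero. So the entries of the product are nilpotent in the universal case. Hence there is $\mu=\mu(p,r)\ge1$ such that, in every case,
\begin{equation}\label{nil}
\mbox{each entry $z$ of $X_1\cdots X_r$ satisfies $z^\mu=0$.}
\end{equation}
Put $q=p^r$ and $M=q(d+1)\mu$.

We use the notation above for the parameters $t_i=f_i^q$, and put $t=t_1$. Then $S\subset R^q$. The order valuation of $k[[\underline f]]$ is the only extension of that of $S$, so $B:=B(\underline t)$ equals $B(\underline f)$.

Assume that $\cN$ is a Cohen-Macaulay bundle of rank $r$. By Lemmas~\ref{unip} and \ref{filtration},
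\[
N=H^0(U,(F^r)^*\cN)=H^0(U,\cN\otimes F^r_*\cO_U)
\]
is a maximal Cohen-Macaulay module of rank $r$; here $R$ acts through the first description. The operators $\nabla_\alpha=1\otimes D_\alpha$ on $N$ are $S$-linear. They satisfy (b) and
\begin{equation}\label{leibniz}
\nabla_\alpha(ax)=\sum_{\beta\le\alpha}D_\beta(a)\nabla_{\alpha-\beta}(x).
\end{equation}
By the same lemmas, the image of $\nabla_\omega$ is the image of $H^0(U,\cN)$ in $N$, and it is a non-zero direct summand of $N$ over $S$. Hence $\nabla_\omega N_V\not\subset tN_V$.

Put $N_B=BN_V$. It is a free $B$-module of rank $r$, and $t^dN_B\subset N_V\subset N_B$ by Proposition~\ref{lattice}. Therefore
\begin{equation}\label{large}
\nabla_\omega N_B\not\subset t^{d+1}N_B .
\end{equation}
By (\ref{leibniz}) and the hypothesis, the $\nabla_\alpha$ preserve $N_B$ and act $B$-linearly on $N_B/t^{(d+1)\mu}N_B$. Let $\epsilon_1,\dots,\epsilon_d$ be the standard basis of $\Z^d$. By (b), the operators $\nabla_{p^j\epsilon_i}$ with $0\le j<r$ commute and have zero $p$-th power, and $\nabla_\omega$ is a non-zero constant multiple of $\prod_{i,j}\nabla_{p^j\epsilon_i}^{p-1}$. This product has at least $r$ factors. By (\ref{nil}) and the normality of $B$, a product of $r$ of them maps $N_B$ into $t^{d+1}N_B$. This contradicts (\ref{large}).
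\end{proof}

\section{Cusps defined by additive automorphisms}\label{cusp}

Let $\tau$ act on every $\Fp$-algebra as the $p$-th power map. Then $\Fp[\tau]$ acts by additive maps that commute with all ring homomorphisms, and $\Fp[\tau^{\pm1}]$ acts on perfect rings. A matrix $\gamma\in GL_d(\Fp[\tau])$ defines a $k$-automorphism $x\mapsto\gamma x$ of $k[x]=k[x_1,\dots,x_d]$, which we also denote by $\gamma$. Let $K=\Fp((\tau^{-1}))$, with the degree function given by $\deg\tau=1$.

\begin{Lemma}\label{units}
There exist a subgroup $\Lambda$ of finite index in $\{n\in\Z^d\mid\sum_in_i=0\}$, a homomorphism $n\mapsto\gamma_n$ from $\Lambda$ to $GL_d(\Fp[\tau])$, and $L_\infty\in SL_d(K)$ such that, for all $n\in\Lambda$,
\begin{itemize}
\item[(1)] $\gamma_n\equiv1\pmod\tau$;
\item[(2)] $L_\infty\gamma_nL_\infty^{-1}$ is diagonal, and its $i$-th entry has leading term $\tau^{n_i}$.
\end{itemize}
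\end{Lemma}

\begin{proof}
Let $C$ be the companion matrix of $\prod_{j=1}^d(X-\tau^j)-1$. The equation $z=\prod_{j\ne i}(\tau^i-\tau^j+z)^{-1}$ has a solution $z\in K$ of negative degree, by the contraction principle. So the polynomial has $d$ distinct roots $\lambda_i\in K$ with $\deg(\lambda_i-\tau^i)<0$, and $C$ is diagonalized by some $L_\infty\in SL_d(K)$.

The matrices $C-\tau^j$ commute and their product is $1$, so they lie in $GL_d(\Fp[\tau])$. The integer matrix $(\deg(\lambda_i-\tau^j))_{i,j}$ has zero row sums, and its off-diagonal entries are $\max(i,j)>0$. Thus it is symmetric, and its kernel is spanned by $(1,\dots,1)$, as one sees by looking at a largest coordinate. Hence the degrees of the eigenvalues identify the group generated by $C-\tau,\dots,C-\tau^{d-1}$ with a subgroup of finite index in $\{\sum_in_i=0\}$. Conditions (1) and (2) hold on a smaller subgroup of finite index.
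\end{proof}

For $n\in\Lambda$ write $p^n=(p^{n_1},\dots,p^{n_d})$, and put $\one=p^0$. Vectors are multiplied coordinatewise. Set $\ell_n(v)=\sum_ip^{n_i}v_i$, so that $\ell_m(p^nv)=\ell_{m+n}(v)$. We define
\begin{align*}
\sigma&=\{v\in\R_{\ge0}^d\mid \ell_n(v)\ge\ell_0(v)\mbox{ for all }n\in\Lambda\},&
\Delta&=\{v\in\sigma\mid\ell_0(v)=1\},\\
\sigma_n&=\{v\in\sigma\mid\ell_n(v)=\ell_0(v)\},&
\Sigma&=\{n\in\Lambda\mid\sigma_n\ne0\}.
\end{align*}

\begin{Lemma}\label{cone}
\begin{itemize}
\item[(1)] There is $\kappa>0$ such that $\kappa\le v_i\le1$ for all $v\in\Delta$ and all $i$.
\item[(2)] The set $\Sigma$ is finite, and $\sigma$ is a $d$-dimensional rational polyhedral cone. Its dual cone $\sigma^\vee$ is generated by $\one$ and the vectors $p^n-\one$ with $n\in\Sigma$.
\item[(3)] We have $p^n(\sigma_n\cap\sigma_{n+m})=\sigma_{-n}\cap\sigma_m$ for $n,m\in\Lambda$. In particular $\Sigma=-\Sigma$.
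\item[(4)] The set $\Sigma$ generates $\Lambda$.
\end{itemize}
\end{Lemma}

\begin{proof}
For each $i$ there is $n\in\Lambda$ with $n_j<0$ for all $j\ne i$. So no non-zero $v\in\sigma$ has $v_i=0$, and (1) follows since $\Delta$ is compact.

As $n\to\infty$ in $\Lambda$, we have $\ell_n\to\infty$ uniformly on compact subsets of $\R^d_{>0}$. Hence $\Sigma$ is finite, and the inequalities with $n\notin\Sigma$ hold on a neighbourhood of $\Delta$. By convexity, $\Delta$ is defined in the hyperplane $\ell_0=1$ by the inequalities with $n\in\Sigma$ alone. The point $\one/d$ is an interior point of $\Delta$, by the inequality of arithmetic and geometric means. This proves (2).

The identity $\ell_m(p^nv)=\ell_{m+n}(v)$ gives (3). Finally, $p^{-n}(\sigma\setminus0)$ is the set of points of $\R^d_{>0}$ at which $\ell_n$ is the least of the $\ell_m$. These sets form a locally finite closed covering of a connected space, and those for $n$ and $n'$ meet only if $n'-n\in\Sigma$. This proves (4).
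\end{proof}

We now choose coordinates in which the $\gamma_n$ with $n\in\Sigma$ are nearly monomial. The group $SL_d(K)$ is generated by elementary matrices, so $SL_d(\Fp[\tau^{\pm1}])$ is dense in it. Take a matrix of this subgroup close to $L_\infty$, and multiply it by a power of $\tau$ to get a matrix $L$ over $\Fp[\tau]$. Put
\[
\eta=Lx,\qquad z_i=\eta_i^{-1},\qquad u=z_1\cdots z_d .
\]
Then $k[\eta]\subset k[x]\subset k[\eta^{1/Q}]$ for some $Q$, and $\gamma_n(\eta)=L\gamma_nL^{-1}\eta$. If the approximation is close enough, then for $n\in\Sigma$ the $i$-th diagonal entry of $L\gamma_nL^{-1}$ has leading term $\tau^{n_i}$, and the other entries have degree as negative as we like. By Lemma~\ref{cone} (1), we may therefore assume that there is $c_1>0$ such that
\begin{equation}\label{monomial}
\gamma_n(\eta_i)=\eta_i^{p^{n_i}}(1+\delta_{n,i})\qquad(n\in\Sigma),
\end{equation}
where $\delta_{n,i}$ is an $\Fp$-linear combination of monomials $z^m$ with $m\in\Z[1/p]^d$ and $\langle m,v\rangle\ge c_1$ for all $v\in\Delta$.

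Let $\rho$ be a non-zero face of $\sigma$. Let $T_\rho$ be the $u$-adic completion of $k[z^m\mid m\in\rho^\vee\cap\Z^d]$. It is an F-finite normal ring, and $T_\rho[1/u]$ contains $k[\eta^{\pm1}]$. Inside $T_\rho^{1/Q}[1/u]$ we put
\[
\cA_\rho=T_\rho[1/u][x_1,\dots,x_d],\qquad A_\rho=\cA_\rho\cap T_\rho^{1/Q}.
\]
Thus $A_\rho$ is the integral closure of $T_\rho$ in $\cA_\rho$, and $\cA_\rho=A_\rho[1/u]$.

\begin{Lemma}\label{charts}
\begin{itemize}
\item[(1)] The elements $x_1,\dots,x_d$ form a $p$-basis of $\cA_\rho$. In particular $\cA_\rho$ is regular.
\item[(2)] The ring $A_\rho$ is normal and finite over $T_\rho$, and $A_\rho=T_\rho\otimes_{T_\sigma}A_\sigma$. Hence $\Spf A_\rho$ is open in $\Spf A_\sigma$.
\item[(3)] If $\rho\subset\sigma_n$, then the automorphism $\gamma_n$ of $k[x]$ extends uniquely to a homomorphism $\cA_{p^n\rho}\to\cA_\rho$ that maps $A_{p^n\rho}$ into $A_\rho$ and $u$ into $uA_\rho^\times$. These extensions are compatible with composition, so they are isomorphisms.
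\end{itemize}
\end{Lemma}

\begin{proof}
(1) The map $k[\eta]\to T_\rho[1/u]$ is flat, so $\cA_\rho=T_\rho[1/u]\otimes_{k[\eta]}k[x]$. Its relative Frobenius is an isomorphism, because this is true for localizations and for completions of F-finite rings. By base change, the relative Frobenius of $k[x]\to\cA_\rho$ is an isomorphism too.

(2) The ring $T_\rho^{1/Q}$ is finite over $T_\rho$, and $A_\rho$ is integrally closed in the regular ring $A_\rho[1/u]$. The intersection defining $A_\sigma$ commutes with the flat base change $T_\sigma\to T_\rho$, which is a completed localization.

(3) The element $\delta_{n,i}$ is topologically nilpotent in $T_\rho^{1/Q}$ for large $Q$. By (\ref{monomial}), $\gamma_n(\eta_i)$ is a unit in an integral extension of $\cA_\rho$, hence in $\cA_\rho$. Moreover $\gamma_n(z^m)$ is $z^{p^nm}$ times a unit of $T_\rho^{1/Q}$. So $\gamma_n(z^m)\in A_\rho$ for $m\in(p^n\rho)^\vee\cap\Z^d$. Since $\ell_n=\ell_0$ on $\rho$, we have $\gamma_n(u)\in uA_\rho^\times$. By completion we get a map $T_{p^n\rho}\to A_\rho$. We extend it to perfections and invert $u$. The resulting map agrees with $\gamma_n$ on $k[\eta]$, hence on $k[x]$, and it restricts to the required homomorphism. Any such homomorphism is determined on $T_{p^n\rho}$ by continuity, and then on $A_{p^n\rho}$ by taking $Q$-th powers.
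\end{proof}

Let $\Lambda'\subset\Lambda$ be a subgroup of finite index such that $\Sigma\to\Lambda/\Lambda'$ is injective. Take a copy $\fY_a$ of $\Spf A_\sigma$ for each $a\in\Lambda/\Lambda'$. We call these copies {\em charts}. For $n\in\Sigma$, identify the open subset $\Spf A_{\sigma_n}$ of $\fY_a$ with the open subset $\Spf A_{\sigma_{-n}}$ of $\fY_{a+n}$ by means of $\gamma_n$. By Lemma~\ref{cone} (3) and Lemma~\ref{charts} (3), this is a gluing datum. It defines a Noetherian formal scheme $\fY(\Lambda')$, with an invertible ideal of definition $\cI$ generated by $u$ on each chart. We fix one such subgroup $\Lambda_0$, and put $\fY=\fY(\Lambda_0)$.

\begin{Lemma}\label{ample}
The scheme $E\subset\fY$ defined by $\cI$ is projective of dimension $d-1$, and $\cI|_E$ is ample.
\end{Lemma}

\begin{proof}
Take $Q$ with $Qp^n\in\Z^d$ for all $n\in\Sigma$. For $b\in\Lambda/\Lambda_0$, define a section $s_b$ of $\cI^Q$ on $\fY_a$ to be $z^{Qp^n}$ if $b=a+n$ with $n\in\Sigma$, and $0$ otherwise.

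Consider the overlap of $\fY_a$ and $\fY_{a+m}$. By (\ref{monomial}), the ratio of $\gamma_m(z^{Qp^{n-m}})$ and $z^{Qp^n}$ is $1$ modulo topologically nilpotent elements. If one of $n$ and $n-m$ is not in $\Sigma$, then $\sigma_m\cap\sigma_n=0$ by Lemma~\ref{cone} (3), so $z^{Qp^n}/u^Q$ is topologically nilpotent on the overlap. Therefore $s_b$ is a well-defined global section of $\cI^Q|_{E_{\rm red}}$.

The section $s_b$ is invertible exactly on $\fY_b$. By Lemma~\ref{cone} (2), $A_\sigma/uA_\sigma$ is finite over the $k$-algebra generated by the $z^{Q(p^n-\one)}$ with $n\in\Sigma$. Hence the $s_b$ define a finite morphism from $E_{\rm red}$ to a projective space. Each chart is homeomorphic to the boundary of a $d$-dimensional affine toric variety, so $\dim E=d-1$.
\end{proof}

By Serre's vanishing theorem, $H^1(E,\cI^j/\cI^{j+1})=0$ for large $j$. So sections of high powers of $\cI|_E$ lift to $\fY$. We can therefore choose $c_0>0$ and $g_1,\dots,g_d\in H^0(\fY,\cI^{c_0})$ generating $\cI^{c_0}$. Let $Z$ be the blowing-up of $\Spec k[[g_1,\dots,g_d]]$ at the closed point, and let $\hat Z$ be its completion along the exceptional divisor. The $g_i$ define an adic morphism $\fY\to\hat Z$, which is finite by Lemma~\ref{ample}.

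By a {\em covering} of $\fY$ we mean a finite \'etale $\cA_\sigma$-algebra for each chart, together with isomorphisms over the overlaps that satisfy the cocycle condition. If $\cA'$ is the resulting algebra over $\cA_\rho$ on a chart or an overlap, then $A'$ denotes the integral closure of $A_\rho$ in $\cA'$.

\begin{Proposition}\label{algebraize}
For every covering of $\fY$, the formal schemes $\Spf A'$ glue to the completion of a normal scheme $Y'$ finite over $Z$. Put $U'=Y'\setminus V(\cI)$.
\begin{itemize}
\item[(1)] The ring $H^0(Y',\cO)$ is a product of isolated singularities, one for each connected component of $Y'$, and $U'$ is the disjoint union of their punctured spectra.
\item[(2)] Morphisms between coherent sheaves on $U'$ are the same as compatible families of morphisms between the associated $\cA'$-modules. Exactness can be tested on these modules.
\end{itemize}
\end{Proposition}

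\begin{proof}
By excellence, $A'$ is finite over $A_\rho$ and its formation commutes with completed localization. We obtain a coherent sheaf of algebras on $\hat Z$. By Grothendieck's existence theorem (Section~5.1 in \cite{EGA}), completion is an equivalence between coherent sheaves on $Z$ and on $\hat Z$. This gives $Y'$.

Every point of $Y'$ specializes to a closed point lying in $V(\cI)$. At such a point, $Y'$ and $A'$ have the same completed local ring. So $Y'$ is normal of pure dimension $d$, and $U'$ is regular. Since $U'$ is finite over the punctured spectrum of $k[[g_1,\dots,g_d]]$, (1) follows.

For coherent sheaves $\cF,\cG$ on $Y'$ we have ${\rm Hom}_{U'}(\cF,\cG)=\varinjlim_j{\rm Hom}_{Y'}(\cF,\cI^{-j}\otimes\cG)$. Also $\cF|_{U'}=0$ if and only if a power of $\cI$ kills the completion of $\cF$. Thus (2) follows from the existence theorem.
\end{proof}

The module associated with $F^e_*\cO_{U'}$ is $F^e_*\cA'$, because $F^e_*$ commutes with completion.

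A {\em boundary valuation} of $A'$ is the discrete valuation $w$ at a minimal prime of $uA'$, normalized by $w(u)=1$ and extended to the perfection of $\cA'$. The {\em order} $\ord(a)$ of an element is the minimum of the $w(a)$. By normality, $a\in\cA'$ lies in $u^jA'$ if and only if $\ord(a)\ge j$. Elements of positive order are topologically nilpotent. Given $w$, we always write
\[
v=(w(z_1),\dots,w(z_d)).
\]
This vector lies in $\Delta\cap\rho$, since $w(z^m)\ge0$ for $m\in\rho^\vee\cap\Z^d$.

\section{A tower of Artin-Schreier coverings}\label{tower}

Here we construct the rings of characteristic $p$ from which the rings of the main theorem are made.

\begin{Theorem}\label{charp}
There is an isolated singularity $R$ with coefficient field $\Fp$ such that, for every perfect field $k$ of characteristic $p$, the ring $R_k=R\,\hat\otimes_{\Fp}k$ is an isolated singularity without maximal Cohen-Macaulay modules.
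\end{Theorem}

Fix an integer $l\ge2$, prime to $p$, with $c_2:=c_1-1/l>0$. For $s\ge0$ put
\[
\cA_{\rho,s}=\cA_\rho[y_1,\dots,y_d]\big/\bigl(\xi_1^l-\eta_1,\dots,\xi_d^l-\eta_d\bigr),\qquad\mbox{where }\xi_i=(\tau-1)^sy_i .
\]
The algebra $\cA_{\rho,0}$ is finite \'etale over $\cA_\rho$. The map $y_i\mapsto y_i^p-y_i$ makes $\cA_{\rho,s+1}$ a torsor over $\cA_{\rho,s}$ under $\Fp^d$, acting by translation. Let $A_{\rho,s}$ be the integral closure of $A_\rho$ in $\cA_{\rho,s}$. The element $y_i$ divides $\xi_i$, so it is a unit of $\cA_{\rho,s}$. Every boundary valuation satisfies
\begin{equation}\label{wy}
w(\xi_i)=-v_i/l,\qquad w(y_i)=-v_i/(lp^s).
\end{equation}

\begin{Lemma}\label{glue}
If $\rho\subset\sigma_n$, then $\gamma_n$ extends uniquely to a homomorphism $\cA_{p^n\rho,s}\to\cA_{\rho,s}$ such that each $\gamma_n(y_i)-y_i^{p^{n_i}}$ has positive order. This order is then at least $c_2$.
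\end{Lemma}

\begin{proof}
Since $\cA_{p^n\rho,s}$ is \'etale over $\cA_{p^n\rho}$, we may replace the target by its perfection. Put
\[
\xi_i'=\xi_i^{p^{n_i}}(1+\delta_{n,i})^{1/l},\qquad \varepsilon_i=\xi_i'-\xi_i^{p^{n_i}},\qquad y_i'=y_i^{p^{n_i}}+(\tau-1)^{-s}\varepsilon_i .
\]
Here we use the binomial series, and we expand $(\tau-1)^{-s}$ in $\Fp[[\tau]]$. Since $p^nv\in\Delta$, we have $w(\xi_i^{p^{n_i}})\ge-1/l$. Hence $\ord(\varepsilon_i)\ge c_2$, and the series converge in $A_{\rho,s}^{1/Q}$ for large $Q$. We have $(\tau-1)^sy_i'=\xi_i'$ and $(\xi_i')^l=\gamma_n(\eta_i)$. So $y_i\mapsto y_i'$ is an extension as required.

Let $y_i\mapsto y_i''$ be another one, and put $\xi_i''=(\tau-1)^sy_i''$. Then $\xi_i''/\xi_i'$ is an $l$-th root of unity that differs from $1$ by an element of positive order. So it equals $1$. Then $y_i''-y_i'$ has positive order and is killed by $(\tau-1)^s$, so it is $0$.
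\end{proof}

By uniqueness, these maps satisfy the cocycle condition. They are also compatible with the maps $\cA_{\rho,s}\to\cA_{\rho,s+1}$ and with translation by $\Fp^d$. Thus the algebras $\cA_{\sigma,s}$ form a covering.

Let $R_k$ be the ring $H^0(Y',\cO)$ of the covering of $\fY$ with $s=0$. The ring $A_{\sigma,0}$ is a purely inseparable extension of the completion of $k[z^m\mid m\in\sigma^\vee\cap\frac1l\Z^d]$. So each chart is connected and has a $k$-rational point. By Lemma~\ref{cone} (4) and Proposition~\ref{algebraize}, $R_k$ is an isolated singularity with coefficient field $k$. All choices, including that of the $g_i$, can be made over $\Fp$, and the charts over $k$ arise from those over $\Fp$ by completed base change. Flat base change along $\Fp[[g]]\to k[[g]]$ gives $R_k=R_{\Fp}\hat\otimes_{\Fp}k$.

It remains to show that $R_k$ has no maximal Cohen-Macaulay module. Such a module would give one over $R_{\bar k}$. So, for the rest of this section, {\em we assume that $k$ is algebraically closed, and we fix an integer $r\ge1$}. Put $q=p^r$ and
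\[
\Lambda_1=\{n\in\Lambda_0\mid\gamma_n\equiv1\ \ ({\rm mod}\ \tau^r)\}.
\]
By Lemma~\ref{units} (1), $\Lambda_0/\Lambda_1$ is a finite $p$-group. The map $\fY(\Lambda_1)\to\fY$ is a torsor under this group, trivial over each chart. Hence the algebras $\cA_{\sigma,s}$ on the charts of $\fY(\Lambda_1)$ form a covering of $\fY$. Let $U_s\subset Y_s$ be the schemes attached to it by Proposition~\ref{algebraize}. In the tower
\begin{equation}\label{thetower}
\cdots\to U_2\to U_1\to U_0\to\Spec R_k\setminus\{\m\},
\end{equation}
every map is a torsor under a finite $p$-group. We prove three lemmas about this tower. Their constants may depend on $r$, but not on $s$.

\begin{Lemma}\label{deep}
There is $c>0$ such that, for every $s$, each connected component of $U_s$ has a frame of level $r$ with the following property. If $w$ is a boundary valuation on this component and $b$ is a rational function with $w(b)\ge0$, then $w(D_\alpha b)\ge c$ for all $\alpha\ne0$.
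\end{Lemma}

\begin{proof}
Choose a representative $\tilde a\in\Lambda$ of each $a\in\Lambda/\Lambda_1$. On the chart with index $a$, put $x'=\gamma_{-\tilde a}x$. By Lemma~\ref{charts} (1) and \'etaleness, $x'$ is a $p$-basis of $\cA_{\sigma,s}$. So we have the Taylor homomorphism
\[
\Psi:\cA_{\sigma,s}\to\cA_{\sigma,s}[[h_1,\dots,h_d]],\qquad \Psi(b)=\sum_{\alpha}D_\alpha(b)h^\alpha,\qquad\Psi(x')=x'+h .
\]
The operator $D_\alpha$ is linear over $Q$-th powers if all $\alpha_i<Q$. On an overlap, the two systems $x'$ are related by some $\gamma_n$ with $n\in\Lambda_1$, so they differ by $q$-th powers. Hence the operators $D_\alpha$ with all $\alpha_i<q$ agree on overlaps. They satisfy the conditions of Definition~\ref{frame} on each chart. By Proposition~\ref{algebraize} (2), they define a frame.

We have $\Psi(\eta_i)=\eta_i(1+z_i\lambda_i)$, where $\lambda=L\gamma_{\tilde a}h$ is a vector of polynomials in $h$ over $\Fp$. Take a rational number $c>0$ such that $c\deg\lambda_i<\kappa/2$ for all $i$ and all $a$.

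Let $w$ be a boundary valuation of $A_{\sigma,s}$, defined on the fraction field $\Omega$ of a factor of this ring. Put
\[
\wt w\Bigl(\sum_\alpha b_\alpha h^\alpha\Bigr)=\inf_\alpha\bigl(w(b_\alpha)-c|\alpha|\bigr).
\]
By Gauss's lemma, $\wt w$ is a valuation on the subring $\mathcal B\subset\Omega[[h]]$ where $\wt w>-\infty$. So $\mathcal B^+=\{\wt w\ge0\}$ is integrally closed in $\mathcal B$. Note that $\mathcal B^+$ is $h$-adically closed in $\Omega[[h]]$.

We have $\wt w(z_i\lambda_i)>v_i/2$. Hence $\wt w(\Psi(z^m))=w(z^m)$ for all $m\in\Z^d$. For every $Q$, the ring $T_\sigma$ is spanned over $T_\sigma^Q$ by monomials. Taking $Q$ larger than all $\alpha_i$, we get $w(D_\alpha b)\ge c|\alpha|$ for $b\in T_\sigma$. In other words, $\Psi(T_\sigma)\subset\mathcal B^+$.

Next, $\Psi(\xi_i)=\xi_i(1+z_i\lambda_i)^{1/l}$. By (\ref{wy}) and $l\ge2$, we have $\Psi(\xi_i)-\xi_i\in\mathcal B^+$. Therefore
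\[
\Psi(y_i)-y_i=(\tau-1)^{-s}\bigl(\Psi(\xi_i)-\xi_i\bigr)\in\mathcal B^+,
\]
where the series converges $h$-adically. Also $\Psi(x_i)$ and $\Psi(1/u)$ lie in $\mathcal B$. Thus $\Psi(\cA_{\sigma,s})\subset\mathcal B$. Since $A_{\sigma,s}$ is integral over $T_\sigma$, we conclude that $\Psi(A_{\sigma,s})\subset\mathcal B^+$.

If $b\in A_{\sigma,s}$ and $w(b)=0$, then $\Psi(b)$ is invertible in $\mathcal B^+$, by the geometric series. The valuation ring of $w$ is a localization of $A_{\sigma,s}$, so $\Psi$ maps it into $\mathcal B^+$. This is the assertion.
\end{proof}

\begin{Lemma}\label{uniform}
There is an integer $C\ge1$ such that $H^1(Y_s,\cI^C)\to H^1(Y_s,\cI)$ is zero for every $s$.
\end{Lemma}

\begin{proof}
We first show that there is $\nu>0$ such that
\begin{equation}\label{kill}
g_i^\nu\,H^j(Y_s,\cI^m)=0\qquad\mbox{for all $i$, all $s$ and all $j,m\ge1$.}
\end{equation}
The open subset $g_i\ne0$ of $Y_0$ is affine and regular, so it has a Frobenius splitting. Multiplying the splitting by a power of $g_i$, we get an $\cO_{Y_0}$-linear map $\varphi:\cO_{Y_0}^{1/p}\to\cI^2\cO_{Y_0}$ such that $g:=\varphi(1)$ is a power of $g_i$. Since $U_s\to U_0$ is \'etale, base change gives $\varphi_s:\cO_{U_s}^{1/p}\to\cO_{U_s}$.

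We claim that $\varphi_s$ maps $\cO_{Y_s}^{1/p}$ into $\cO_{Y_s}$. The monomials $e_\beta=y^\beta$ with all $\beta_i<p^s$ form a basis of $\cA_{\sigma,s}$ over $\cA_{\sigma,0}$. The polynomial $\pi(X)=(\tau-1)^sX$ has derivative $\pm1$. By Euler's formula, the dual basis $e_\beta^*$ for the trace consists, up to sign, of products of coefficients of the polynomials $(\pi(X)-\pi(y_i))/(X-y_i)$. So each $e^*_\beta$ is an $\Fp$-linear combination of the $e_{\beta'}$. By (\ref{wy}), all these elements have order at least $-1$. For $b\in A_{\sigma,s}^{1/p}$ we have ${\rm Tr}(be_\beta^*)\in u^{-1}A_{\sigma,0}^{1/p}$. Hence
\[
\varphi_s(b)=\sum_\beta\varphi\bigl({\rm Tr}(be_\beta^*)\bigr)e_\beta\in A_{\sigma,s},
\]
which proves the claim.

If a linear map $\psi:\cO_{Y_s}^{1/Q}\to\cO_{Y_s}$ sends $1$ to $g^2$, then so does the map $b\mapsto\varphi_s\bigl(g^{(p-2)/p}\psi^{1/p}(b)\bigr)$ on $\cO_{Y_s}^{1/pQ}$. By induction, multiplication by $g^2$ factors through $\cO_{Y_s}^{1/Q}$ for every $Q$. On $H^j(Y_s,\cI^m)$ it therefore factors through $H^j(Y_s,\cI^{mQ})$. This group is zero for large $Q$, because $\cI$ is ample on $Y_s$. This proves (\ref{kill}).

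Let $\cG$ be a vector bundle on $Y_0$, pulled back to each $Y_s$. We say that $H^j(\cG)$ is {\em uniformly zero} if there are $m_0$ and $C_0$ such that
\[
H^j(Y_s,\cG\otimes\cI^{m+C_0})\to H^j(Y_s,\cG\otimes\cI^m)
\]
is zero for all $s$ and all $m\ge m_0$. In a long exact sequence, this property passes from the two neighbours of a term to the term itself. We show by descending induction that $H^j(\cO)$ is uniformly zero for all $j\ge1$. The case $j=1$ gives the lemma.

For $j\ge d$ the groups vanish, since $Y_s$ is covered by $d$ affine open sets. Let $j\ge1$, and assume the assertion in all higher degrees. Put $a=c_0\nu$. The $g_i^\nu$ generate $\cI^a$, so we have an exact sequence
\[
0\to\mathcal K\to(\cI^{-a})^{\oplus d}\to\cO\to0 .
\]
The Koszul complex resolves $\mathcal K$ by direct sums of powers of $\cI$. Hence $H^{j+1}(\mathcal K)$ is uniformly zero, say with constants $m_0>a$ and $C_0$. For $m\ge m_0$, the image in $H^j(Y_s,\cI^m)$ of a class in $H^j(Y_s,\cI^{m+C_0})$ therefore comes from some $(\zeta_i)\in H^j(Y_s,\cI^{m-a})^{\oplus d}$. Its further image in $H^j(Y_s,\cI^{m-a})$ is $\sum_ig_i^\nu\zeta_i$, which is zero by (\ref{kill}).
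\end{proof}

\begin{Lemma}\label{small}
Let $j$ be a sufficiently large integer, and put $s=2dj$. Let $Y'$ be a connected component of $Y_s$, and put $R'=H^0(Y',\cO)$. Then $R'$ has a system of parameters $\underline f$ such that the valuations at the maximal ideals of $B(\underline f)$ are restrictions of boundary valuations $w$ with $w(f_1)=1/(lp^j)$.
\end{Lemma}

\begin{proof}
Put $Q=p^{(2d-1)j}$. For $n\in\Lambda$, consider the element
\[
\mu_n=\prod_iy_i^{-Qp^{n_i}}
\]
of the perfection of $\cA_{\sigma,s}$. By (\ref{wy}),
\begin{equation}\label{wmu}
w(\mu_n)=\ell_n(v)/(lp^j).
\end{equation}
Call $n$ {\em short} if all $n_i\le2j$. There are finitely many short vectors. If $n$ is short, then all $n_i\ge-2(d-1)j$. So each $Qp^{n_i}$ is an integer divisible by $p^j$, and $\mu_n\in\cA_{\sigma,s}$. If $n$ is not short, then $\ell_n\ge\kappa p^{2j}$ on $\Delta$.

For $b\in\Lambda/\Lambda_1$, define a function on the chart with index $a$ by
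\[
\theta_{b,a}=\sum_{n\ {\rm short},\ a+n=b}\mu_n .
\]
We compare these functions on the overlap of the charts $a$ and $a+m$, where $m\in\Sigma$. By Lemma~\ref{glue}, $\gamma_m(y_i)=y_i^{p^{m_i}}(1+\varepsilon)$ with $\ord(\varepsilon)\ge c_2$. Hence
\[
\ord\bigl(\gamma_m(\mu_n)-\mu_{n+m}\bigr)\ge c_2p^j\qquad\mbox{for short $n$.}
\]
Up to such errors, $\gamma_m(\theta_{b,a+m})-\theta_{b,a}$ is a sum of terms $\pm\mu_n$ for which $n$ or $n-m$ is not short. On the overlap both $v$ and $p^mv$ lie in $\Delta$, and $\ell_n(v)=\ell_{n-m}(p^mv)$. By (\ref{wmu}), these terms have order at least $\kappa p^j/l$.

For large $j$, the differences therefore form a \v Cech cocycle with values in $\cI^C$, where $C$ is as in Lemma~\ref{uniform}. Coherent cohomology on $Y_s$ agrees with that on its completion (Section~4.1 in \cite{EGA}). So the cocycle is a coboundary with values in $\cI$. We obtain $\theta_b\in H^0(Y_s,\cO)$ such that $\ord(\theta_b-\theta_{b,a})\ge1$ on each chart.

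On $\Delta$ we have $\ell_n\ge1$ for all $n$, and $\ell_n>1$ for $0\ne n\in\Lambda_1$, since such an $n$ is not in $\Sigma$. Hence, on the chart with index $a$, all the $\theta_b/\mu_0$ lie in $A_{\sigma,s}$, and $\theta_a/\mu_0$ is a unit. Thus the $\theta_b$ generate an invertible ideal $\mathcal J$ with $\mathcal J^{lp^j}=\cI$.

The closed fibre of $Y'$ has dimension $d-1$, and $k$ is infinite. So $d$ general $k$-linear combinations $f_1,\dots,f_d$ of the $\theta_b$ generate $\mathcal J$ on $Y'$. They form a system of parameters of $R'$. They define a morphism from $Y'$ to the blowing-up of $\Spec k[[\underline f]]$ at the closed point, which is finite because $\mathcal J$ is ample. Since $Y'$ is normal, the local rings of $B(\underline f)$ at its maximal ideals are those of $Y'$ at the generic points of $V(\mathcal J)$. At these points $f_1$ generates $\mathcal J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{charp}]
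Assume that $R_k$ has a maximal Cohen-Macaulay module of rank $r$. Let $M=M(p,d,r)$ be as in Theorem~\ref{criterion}, and let $c$ be as in Lemma~\ref{deep}. Take $j$ so large that Lemma~\ref{small} applies and $M/(lp^j)\le c$. Let $R'$ and $\underline f$ be as in that lemma. By Lemma~\ref{unip} (3) applied to the tower (\ref{thetower}), $R'$ has a maximal Cohen-Macaulay module of rank $r$. On the other hand, $R'$ has a frame of level $r$ with $D_\alpha(B(\underline f))\subset f_1^MB(\underline f)$ for all $\alpha\ne0$, by Lemmas~\ref{deep} and \ref{small}. This contradicts Theorem~\ref{criterion}. The ring $R_k$ was defined before $r$ was chosen, so every rank is excluded.
\end{proof}

\section{Proof of the main theorem}\label{proof}

We now pass to mixed characteristic.

\begin{Theorem}\label{main}
\maintheorem
\end{Theorem}

We work in the following situation. Let $S$ and $\wt S$ be $d$-dimensional complete regular local rings. Suppose that each contains a non-zero element of the maximal ideal, denoted in both cases by $\varpi$, and that we are given an isomorphism
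\[
S/\varpi^4S\simeq\wt S/\varpi^4\wt S
\]
which matches these elements. Let $P\in S[X]$ be a monic polynomial with $\varpi\in(P,P')S[X]$. Put $C=S[X]/(P)$, and let $R$ be the normalization of $C$. The conductor contains $P'$, so $\fc=\varpi R$ is an ideal of $C$ containing $\varpi$.

Choose a monic $\wt P\in\wt S[X]$ congruent to $P$ modulo $\varpi^4$, and put $\wt C=\wt S[X]/(\wt P)$. Let $\wt\fc\subset\wt C$ be the ideal corresponding to $\fc$ under $C/\varpi^4C\simeq\wt C/\varpi^4\wt C$. We define
\[
\wt R=\varpi^{-1}\wt\fc\subset\wt C[1/\varpi].
\]

\begin{Lemma}\label{close}
\begin{itemize}
\item[(1)] $\wt R$ is a finite $\wt S$-algebra, and $\wt R[1/\varpi]$ is \'etale over $\wt S[1/\varpi]$.
\item[(2)] The rings $R/\varpi^2R$ and $\wt R/\varpi^2\wt R$ are isomorphic.
\item[(3)] Let $\wt N$ be an $\wt R$-module that is finite and free over $\wt S$. Then there is an $R$-module $N$, finite and free over $S$, with $N/\varpi N\simeq\wt N/\varpi\wt N$ as $R/\varpi R$-modules.
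\end{itemize}
\end{Lemma}

\begin{proof}
(1) We have $\fc^2=\varpi\fc$. The ideals $\wt\fc^{\,2}$ and $\varpi\wt\fc$ contain $\varpi^2$, so they are equal as well. Hence $\wt R$ is a ring. In $\wt C$, the element $\wt P'$ divides an element of $\varpi+\varpi^4\wt C$, which is a unit multiple of $\varpi$. This gives the second assertion.

(2) Multiplication by $\varpi$ identifies $R/\varpi^2R$ with $\fc/\varpi^2\fc$. A relation $ab\equiv c$ modulo $\varpi^2R$ is equivalent to $(\varpi a)(\varpi b)\equiv\varpi(\varpi c)$ modulo $\varpi^3\fc$. Since $\varpi^3\fc\supset\varpi^4C$, the ring $R/\varpi^2R$ is determined by $C/\varpi^4C$ together with the images of $\varpi$ and $\fc$. The same description holds for $\wt R$.

(3) Let $X$ act on $\wt N=\wt S^n$ by the matrix $\wt Z$. Take $Z_0\in M_n(S)$ congruent to $\wt Z$ modulo $\varpi^4$. The ring
\[
D=S[1/\varpi][Z_0]\cap M_n(S)
\]
is commutative and finite over $S$, and $P(Z_0)\in\varpi^4D$. As in (1), $P'(Z_0)$ divides $\varpi$ in $D$. Thus $P(Z_0)\in P'(Z_0)^2\varpi^2D$. By Hensel's lemma (Theorem~7.3 in \cite{Ei}), there is $Z\in D$ with $P(Z)=0$ and $Z\equiv Z_0$ modulo $\varpi^2D$.

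The matrix $Z$ makes $N=S^n$ a $C$-module, which agrees with $\wt N$ modulo $\varpi^2$. Since $\wt\fc\wt N\subset\varpi\wt N$, we have $\fc N\subset\varpi N$. Hence $N$ is a module over $R=\varpi^{-1}\fc$. Corresponding elements of $R$ and $\wt R$ act in the same way modulo $\varpi$.
\end{proof}

Both $R$ and $\wt R$ are products of complete local rings, and their local factors correspond to each other by (2).

\begin{Lemma}\label{transfer}
If a local factor $R^\circ$ of $R$ is an isolated singularity without maximal Cohen-Macaulay modules, then so is the corresponding factor $\wt R^\circ$ of $\wt R$.
\end{Lemma}

\begin{proof}
The element $\varpi$ is a non-zero-divisor in both rings. By Lemma~\ref{close} (2), their local rings at corresponding primes containing $\varpi$ have the same dimension, depth and embedding dimension. Together with Lemma~\ref{close} (1), this shows that $\wt R^\circ$ has dimension $d$, depth at least $2$ and a regular punctured spectrum. So it is a normal local ring, hence an isolated singularity.

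A maximal Cohen-Macaulay $\wt R^\circ$-module is free over $\wt S$. By Lemma~\ref{close} (3), it gives a non-zero $R$-module $N$, finite and free over $S$, such that $N/\varpi N$ is supported on $\Spec R^\circ$. Then $N$ is a maximal Cohen-Macaulay $R^\circ$-module.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $R$ be the ring of Theorem~\ref{charp}. By the Cohen-Gabber theorem (see \cite{KS}), $R$ is finite over a subring $S=\Fp[[t_1,\dots,t_d]]$ with separable extension of fraction fields. Let $P$ be the minimal polynomial of a primitive element lying in $R$. Choose a non-zero element $\varpi$ of the maximal ideal of $S$ that lies in $(P,P')S[X]$. Lift it to a power series over $\Z_p$ without constant term. With $W(k)$ the ring of Witt vectors, put
\[
S_k=k[[t_1,\dots,t_d]],\qquad\wt S_k=W(k)[[t_1,\dots,t_d]]/(p-\varpi^4).
\]
Then $\wt S_k$ is a $d$-dimensional complete regular local ring, and $\wt S_k/\varpi^4\wt S_k=S_k/\varpi^4S_k$. This quotient has dimension $d-1$, so $p=\varpi^4$ is not zero in $\wt S_k$.

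The normalization of $S_k[X]/(P)$ is $R\otimes_SS_k=R_k$. Choose $\wt P$ over $\wt S_{\Fp}$, and let $\wt R_k$ be the resulting ring. By Theorem~\ref{charp} and Lemma~\ref{transfer}, it is an isolated singularity with residue field $k$ and without maximal Cohen-Macaulay modules. It contains $\wt S_k$, so it is of mixed characteristic.
\end{proof}

Since $\wt S_k$ is flat over $\wt S_{\Fp}$, the construction also gives
\begin{equation}\label{basechange}
\wt R_k=\wt R_{\Fp}\hat\otimes_{\Z_p}W(k).
\end{equation}

\begin{Remark}
In these examples $p$ is a fourth power. We do not know whether there is a three-dimensional example that is reduced modulo $p$.
\end{Remark}

\section{Applications of Theorem~\ref{main} and its proof}\label{app}

We give three consequences of the construction.

\begin{Theorem}\label{every}
\everyring
\end{Theorem}

\begin{proof}
In dimension at most two, the normalization of a complete local domain is a maximal Cohen-Macaulay module. Let $d=\dim D\ge3$, and let $k$ be an algebraic closure of the residue field of $D$.

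Suppose that $D$ is of mixed characteristic. By Cohen's structure theorem, $D$ is finite over a subring $O[[t]]=O[[t_2,\dots,t_d]]$, where $O$ is a Cohen ring. In the same way $\wt R_{\Fp}$ is finite over a subring $\Z_p[[t]]$. Let $D'$ be the quotient of $D\otimes_{\Z_p[[t]]}\wt R_{\Fp}$ by a prime ideal lying over the zero ideal of $D$. It is a module-finite extension domain of $D$.

A maximal Cohen-Macaulay $D'$-module is finite and free over $O[[t]]$. Choose a local homomorphism $O\to W(k)$, and extend scalars to $W(k)[[t]]$. We obtain a maximal Cohen-Macaulay module over $W(k)[[t]]\otimes_{\Z_p[[t]]}\wt R_{\Fp}$. This ring is $\wt R_k$ by (\ref{basechange}), so no such module exists.

If $D$ has characteristic $p$, the same argument applies to the ring $R$ of Theorem~\ref{charp}, with a coefficient field in place of $O$ and with $d$ variables.
\end{proof}

\begin{Theorem}\label{arith}
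\arithmetic
\end{Theorem}

\begin{proof}
Let $R^\circ$ be the ring of Theorem~\ref{charp}. By a theorem of Artin (Theorem~3.8 in \cite{Ar}; see also \cite{El}), an isolated singularity with perfect coefficient field is the completion of the local ring of a variety at a rational point. Let $R_1$ be such a local ring for $R^\circ$.

Take a system of parameters $a_1,\dots,a_d$ of $R_1$. Take a separating transcendence basis $b_1,\dots,b_d$ of $\Frac R_1$ over $\Fp$. After multiplying by $p$-th powers, we may assume that the $b_i$ lie in a high power of the maximal ideal. Then the elements $t_i=a_i^p+b_i$ form both a system of parameters and a separating transcendence basis. Put $S_0=\Fp[t_1,\dots,t_d]_{(t_1,\dots,t_d)}$, and let $R_0$ be its integral closure in $\Frac R_1$. By Zariski's main theorem, $R_1$ is the localization of $R_0$ at a maximal ideal.

We can now choose $P$ and $\varpi$ as in the proof of Theorem~\ref{main}, with $P\in S_0[X]$ and $\varpi\in\Fp[t_1,\dots,t_d]$. Lift $\varpi$ to a polynomial over $\Z$ without constant term, and put
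\[
\wt S_0=\bigl(\Z[t_1,\dots,t_d]/(p-\varpi^4)\bigr)_{(p,t_1,\dots,t_d)} .
\]
The definition of $\wt R$ in Section~\ref{proof} makes sense for $S_0$, $\wt S_0$ and $R_0$, and it commutes with completion. It gives a finite $\wt S_0$-algebra $\wt R_0$. Let $A$ be its localization at the maximal ideal corresponding to $R_1$. By Lemma~\ref{transfer}, the completion of $A$ is an isolated singularity without maximal Cohen-Macaulay modules. The assertions about $A$ follow by faithful flatness.
\end{proof}

Recall from \cite{BHM} that a sequence of non-zero finitely generated modules $N_e$ over a local ring is {\em lim Cohen-Macaulay} if, for some system of parameters $\underline a$ and all $i>0$, the length of the Koszul homology $H_i(\underline a;N_e)$, divided by the number of generators of $N_e$, tends to $0$.

\begin{Proposition}\label{lim}
The ring $\wt R_k$ of Theorem~\ref{main} has a lim Cohen-Macaulay sequence.
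\end{Proposition}

\begin{proof}
We omit the subscript $k$. The modules $R^{1/Q}$ form a lim Cohen-Macaulay sequence over $R$ (Theorem~5.4 in \cite{BHM}). The ring $R^{1/Q}$ is the normalization of $S^{1/Q}[X]/(P)$, and $\varpi$ lies in the conductor. So the module $N=\varpi R^{1/Q}\simeq R^{1/Q}$ satisfies $\varpi G\subset N\subset G$, where $G=R\otimes_SS^{1/Q}$ is a free $R$-module.

Let $\wt G$ be the free $\wt R$-module of the same rank. Let $\wt N\subset\wt G$ be the submodule corresponding to $N/\varpi^2G$ under Lemma~\ref{close} (2). Then $\wt N/\varpi\wt N\simeq N/\varpi N$, and $\varpi$ is a non-zero-divisor on both modules. Hence $N$ and $\wt N$ have the same number of generators. They also have the same Koszul homology for corresponding systems of parameters beginning with $\varpi$.
\end{proof}

\end{document}
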